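\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\title[Morse subsets of geodesically combable spaces]{Morse subsets of geodesically combable spaces are strongly contracting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}

\newcommand{\from}{\colon\thinspace}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\len}{len}

\begin{document}
\begin{abstract}
  We show that Morse subsets are strongly contracting in every space with a bounded geodesic combing. More generally, it is enough that geodesics can be moved in bounded steps and that balls are undistorted. It follows that every geodesically automatic group has the Morse local-to-global property, and is acylindrically hyperbolic unless it is virtually cyclic or has linear divergence.
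\end{abstract}
\maketitle

The results of this note rest on one estimate, whose terms are explained below.

\begin{proposition}
  Let $\Z$ be a non-empty subset of a $K$--admissible space. If every $(6K,1)$--quasi-geodesic path with endpoints on $\Z$ stays in the open $D$--neighborhood of $\Z$, then $\Z$ is $24(D+K)$--strongly contracting.
\end{proposition}

Throughout, $\X$ is a geodesic metric space, balls are closed, and paths in $\X$ are parameterized by arc length. Let $\pi_\Z(x):=\{z\in\Z\mid d(x,z)\leq d(x,\Z)+1\}$. The set $\Z$ is \emph{$C$--strongly contracting} if $d(x,y)\leq d(x,\Z)$ implies $\diam(\pi_\Z(x)\cup\pi_\Z(y))\leq C$. It is \emph{Morse}, with gauge $\mu$, if for all $L$ and $A$ the $(L,A)$--quasi-geodesics with endpoints on $\Z$ stay within $\mu(L,A)$ of $\Z$.

A \emph{$K$--almost geodesic} is a path whose length exceeds the distance between its endpoints by at most $K$. Its subpaths have the same property. For $K\geq 1$, call $\X$ \emph{$K$--admissible} if it satisfies two conditions:
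\begin{description}
\item[Sweeping] For every point $x$ and every geodesic $\sigma$, say from $y$ to $z$, there are $K$--almost geodesics $\alpha_0,\dots,\alpha_N$ from $x$ to points of $\sigma$ such that $\alpha_0$ ends at $y$, $\alpha_N$ ends at $z$, and consecutive ones are at Hausdorff distance at most $K$. No bound on $N$ is required.
\item[Undistorted balls] Any two points $y,\,z$ of a ball $B(x,r)$ are joined by a path in $B(x,r+K)$ of length at most $Kd(y,z)+K$.
\end{description}

The main examples are the spaces with a \emph{bounded geodesic combing}. By this we mean a constant $k$ and a choice of a $k$--almost geodesic $[x,y]$ for each ordered pair of points, such that $[x,y]$ and $[x,z]$ are at Hausdorff distance at most $k$ whenever $d(y,z)\leq 1$. We assume no relation between paths with different initial points, no compatibility with subpaths, and no equivariance.

Recall from \cite{RusSprTra22} that $\X$ is \emph{Morse local-to-global} if for every choice of Morse gauge and quasi-geodesic constants there is a scale with the following property: a map that is a Morse quasi-geodesic with those parameters on all intervals of that size is globally a Morse quasi-geodesic, with uniform parameters.

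\begin{theorem}
  Let $\X$ be $K$--admissible. A non-empty subset of $\X$ is Morse if and only if it is strongly contracting, and the Morse gauge and the contraction constant are each bounded in terms of the other and $K$. The space $\X$ is Morse local-to-global.

  If an infinite group $G$ acts on $\X$ by isometries, metrically properly and coboundedly, then these conditions on $G$ are equivalent:
  \begin{description}
  \item[Cut point] Some asymptotic cone of $G$ has a cut point.
  \item[Contracting element] There are $g\in G$ and $o\in\X$ such that $i\mapsto g^io$ is a quasi-isometric embedding of $\mathbb{Z}$ with strongly contracting image.
  \item[Acylindricity] $G$ is virtually cyclic or acylindrically hyperbolic.
  \item[Morse line] $G$ contains a bi-infinite Morse quasi-geodesic.
  \end{description}
  The divergence of $G$ is at least quadratic if they hold, and linear if they fail.
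\end{theorem}

See \cite{DruMozSap10} for asymptotic cones and divergence, \cite{Osi16} for acylindrical hyperbolicity, and \cite{Eps92} for automatic groups.

\begin{corollary}
  The theorem applies to every space with a bounded geodesic combing. In particular, let $G$ have an automatic structure consisting of geodesics, for instance a shortlex one. Then Morse subsets of the corresponding Cayley graph are strongly contracting, $G$ is Morse local-to-global, and $G$ is acylindrically hyperbolic, virtually cyclic, or of linear divergence.
\end{corollary}

Dru\c{t}u, Spriano, and Zbinden \cite{DruSprZbi25} proved that spaces with a bounded quasi-geodesic combing have a weak form of the Morse local-to-global property. They obtained the full property under the further hypothesis that the Morse boundary is $\sigma$--compact, which leaves the problem of whether that hypothesis is needed. The corollary settles this problem for geodesic combings. It does not cover arbitrary quasi-geodesic combings, nor, therefore, arbitrary automatic groups.

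Strong contraction has previously been deduced from the Morse property one geometry at a time. This was done for CAT(0) spaces by Sultan \cite{Sul14} and Cashen \cite{Cas20}, for CAT(0) cube complexes by Genevois \cite{Gen19}, for elements of Garside groups by Calvez and Wiest \cite{CalWie21}, for injective spaces by Sisto and Zalloum \cite{SisZal22}, and for geodesics in Hilbert geometries by Islam and Weisman \cite{IslWei24}. Kent and Ricks \cite{KenRic21} obtained a contracting element from a cut point for CAT(0) groups, and Sisto and Zalloum obtained one from a Morse ray for groups acting on injective spaces.

Admissibility is easy to check in examples. CAT(0) spaces have bounded geodesic combings, as do injective spaces \cite{Lan13}. So do the standard Cayley graphs of Coxeter groups \cite{BriHow93} and of Artin groups of large or sufficiently large type \cite{HolRee12, HolRee13}, since these are shortlex automatic.

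Fellow traveling is not needed, however. Sweeping holds whenever geodesics can be chosen to vary continuously with their endpoints, which is the case in every proper, uniquely geodesic space \cite[I.3.13]{BriHae99}. Hilbert geometries are admissible, because straight segments are geodesics and balls are convex. Teichm\"uller space with the Teichm\"uller metric is admissible as well: it is proper and uniquely geodesic, and Lenzhen and Rafi \cite{LenRaf11} showed that geodesics with endpoints in $B(x,r)$ stay in $B(x,r+c)$ for a uniform $c$. Thus all of its Morse subsets have the contraction property that Minsky \cite{Min96} proved for thick geodesics. Some hypothesis on $\X$ is necessary, as the equivalence fails in a Cayley graph of a mapping class group \cite{RafVer21}.

\begin{proof}[Proof of the corollary]
  We show that a bounded geodesic combing with constant $k$ makes $\X$ admissible with $K:=6k+1$. Given a geodesic from $y$ to $z$, choose points $y=u_0,\dots,u_N=z$ on it with $d(u_i,u_{i+1})\leq 1$ and $N\leq d(y,z)+1$. The paths $[x,u_i]$ satisfy the sweeping condition.

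  Now suppose $y,\,z\in B(x,r)$. Let $v_i\in B(x,r)$ be the point of $[x,u_i]$ with parameter $t_i:=\min\{r,\len[x,u_i]\}$. Then $d(y,v_0)\leq k$, $d(z,v_N)\leq k$, and $|t_i-t_{i+1}|\leq k+1$. Some point of $[x,u_{i+1}]$, with parameter $s$, is within $k$ of $v_i$. On either path, the parameter of a point exceeds its distance from $x$ by an amount in $[0,k]$, so $|s-t_i|\leq 2k$. Hence $d(v_i,v_{i+1})\leq 4k+1$. The piecewise geodesic path through $y,v_0,\dots,v_N,z$ lies in $B(x,r+K)$ and has length at most $Kd(y,z)+K$.

  In a geodesic automatic structure, choose one representative for each group element. Representatives of adjacent elements fellow travel. For points $x,\,y$ of the Cayley graph fix nearest vertices $\bar x,\,\bar y$. Let $[x,y]$ run from $x$ to $\bar x$, then along the representative of $\bar x^{-1}\bar y$, then from $\bar y$ to $y$. These paths are $2$--almost geodesics, and they form a bounded geodesic combing.
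\end{proof}

\begin{proof}[Proof of the theorem]
  Strongly contracting sets are Morse, with gauge depending only on the constant \cite[Theorem~1.4]{ArzCasGruHum17}. The proposition gives the converse.

  We use the following result of Sisto and Zalloum \cite[Section~4]{SisZal22}. Given $C$ and quasi-geodesic constants, there is an $L$ such that, in any geodesic metric space, a map whose restrictions to intervals of length at most $L$ are $C$--strongly contracting quasi-geodesics with those constants is itself a strongly contracting quasi-geodesic, with uniform parameters. As they observe, this gives the Morse local-to-global property once Morse and strongly contracting are quantitatively equivalent.

  Now consider $G$, which is finitely generated and quasi-isometric to $\X$. A contracting element for a proper action lies in a virtually cyclic, hyperbolically embedded subgroup \cite[Theorem~H]{BesBroFuj15}, so $G$ is then virtually cyclic or acylindrically hyperbolic \cite[Theorem~1.2]{Osi16}. Infinite virtually cyclic groups contain a Morse line, and so do acylindrically hyperbolic groups \cite{Sis16}. A Morse line gives cut points in asymptotic cones \cite[Proposition~3.24]{DruMozSap10}. It remains to get from a cut point to a contracting element.

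  Suppose that $\Y:=\lim_\omega(\X,o,d/\lambda_n)$ has a cut point, and denote its base point by $o$ as well. Let $\mathbf{G}$ be the group of sequences $(g_n)$ in $G$ with $d(o,g_no)/\lambda_n$ bounded. It acts transitively on the geodesic space $\Y$, so $o$ is a cut point. Say that $p$ \emph{separates} two points if they lie in different components of $\Y\setminus\{p\}$.

  If each $p_i$ in a sequence separates $p_{i-1}$ from $p_{i+1}$, then $p_j$ separates $p_i$ from $p_l$ whenever $i<j<l$. By symmetry it suffices to show that $p_l$ and $p_{j+1}$ lie in the same component of $\Y\setminus\{p_j\}$, and we induct on $l-j$. For $l\geq j+2$ the inductive hypothesis shows that $p_{j+1}$ separates $p_j$ from $p_l$. Then $d(p_j,p_l)>d(p_{j+1},p_l)$, so a geodesic from $p_{j+1}$ to $p_l$ misses $p_j$, as required.

  Next we find $g\in\mathbf{G}$ such that $o$ separates $g^{-1}o$ from $go$. Choose $a,\,b\in\mathbf{G}$ such that $o$ separates $ao$ from $bo$. If neither $a$ nor $b$ will serve as $g$, then $o$ separates $a^{-1}o$ from $bo$, and $b^{-1}o$ from $ao$. The previous paragraph then applies to the sequence $b^{-1}a^{-1}o,\ b^{-1}o,\ o,\ ao,\ abo$, and we take $g:=ab$.

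  Write $g=(g_n)$. Changing $\Y$ by a homothety, we may assume that $\lambda_n=d(o,g_no)\geq 1$ for $\omega$--almost every $n$. The rescaled space $\X_n:=(\X,d/\lambda_n)$ is then still $K$--admissible. Let $c_n\from\mathbb{R}\to\X_n$ be the concatenation of the $\langle g_n\rangle$--translates of a geodesic from $o$ to $g_no$, so that $c_n(i)=g_n^io$. The ultralimit $c$ is $1$--Lipschitz and satisfies $d(c(i),c(i+1))=1$. Moreover, $c(j)$ separates $c(i)$ from $c(l)$ for all integers $i<j<l$. Thus $c$ is a geodesic line, and each $c(j)$, $j\in\mathbb{Z}$, separates its two open half-lines.

  Fix $L$. Since $c$ is geodesic and $c_n$ is periodic, for $\omega$--almost every $n$ all subpaths of $c_n$ of length at most $L$ are $(1,1)$--quasi-geodesics. We claim that, for $\omega$--almost every $n$, their images also satisfy the hypothesis of the proposition in $\X_n$ with $D=7K$.

  If not, there are intervals $I_n\subset[0,L+1]$ and $(6K,1)$--quasi-geodesic paths $\beta_n$ with endpoints on $c_n(I_n)$ that reach distance $7K$ from $c_n(I_n)$. These paths have bounded length. In the limit we get an interval $I$ and a $1$--Lipschitz $(6K,1)$--quasi-geodesic $\beta$ from $c(u)$ to $c(v)$, for some $u,\,v\in I$, that reaches distance $7K$ from $c(I)$. But $\beta$ must visit, in order, the points $c(j)$ with $j$ an integer between $u$ and $v$. These visits cut $\beta$ into pieces whose endpoints lie on $c(I)$ at distance at most $1$ from each other. Each piece has a parameter interval of length at most $12K$, so it stays within $6K$ of $c(I)$. This contradiction proves the claim.

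  By the proposition, for $\omega$--almost every $n$ the subpaths of $c_n$ of length at most $L$ are $192K$--strongly contracting in $\X_n$. This constant does not depend on $L$, so we may take $L$ to be the scale provided by Sisto and Zalloum. Then, for some $n$, the path $c_n$ is a strongly contracting, hence Morse, quasi-geodesic in $\X_n$. It follows that $i\mapsto g_n^io$ is a quasi-isometric embedding into $\X$ with Morse image. By the first part of the theorem, $g_n$ is a contracting element.

  Finally, if no asymptotic cone of $G$ has a cut point then $G$ has linear divergence \cite[Proposition~1.1]{DruMozSap10}. Otherwise, let $\Z:=\langle g\rangle o$ be the $C$--strongly contracting orbit of a contracting element, and argue in the standard way. Fix $\epsilon>0$, let $r$ be large, and consider a path from $g^{-r}o$ to $g^ro$ that avoids $B(o,\epsilon r)$. Points at distance at most $1$ have uniformly close projections to $\Z$. Therefore some subpath projects into $B(o,\epsilon r/2)$ and has endpoints whose projections are at least $\eta r$ apart, where $\eta>0$ is independent of $r$. This subpath stays at distance at least $\epsilon r/2-1$ from $\Z$, so each piece of it of that length moves the projection by at most $C$. Its length is at least $(\eta r/C-1)(\epsilon r/2-1)$.
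\end{proof}

Inequality \eqref{detour} below is a quantitative form of the recurrence property of Morse sets, which originates in \cite{DruMozSap10}. Like Cashen \cite{Cas20}, we apply recurrence to detours with one fixed ratio of length to distance. He builds the detours by comparison with Euclidean triangles. We build one inside a ball that misses $\Z$; convexity of balls also plays a role in \cite{SisZal22}. This detour only controls almost geodesics that come close to $\Z$, and sweeping reduces the general case to that one.

\begin{proof}[Proof of the proposition]
  Set $h(x):=d(x,\Z)$, $q:=6K$, and $E:=D+K$. A primed letter $x'$ always denotes a point of $\pi_\Z(x)$. If $u$ lies on a geodesic from $x$ to $x'$ then $d(u,x')\leq h(x)+1-d(x,u)\leq h(u)+1$, so $x'\in\pi_\Z(u)$.

  First, if $\gamma$ is a path from $a$ to $b$ along which $h\geq D$, then:
  \begin{equation}
    \label{detour}
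    d(a',b')\leq \frac{\len(\gamma)+h(a)+h(b)}{q}+2D+3\tag{$*$}
  \end{equation}
  Indeed, define the \emph{cost} of a path to be its length plus $q-1$ times the amount of time it spends in $\{h<D\}$. Among paths from $a'$ to $b'$, choose $\beta$ with cost within $1$ of the infimum. Comparing $\beta$ with the path in which $\beta|_{[s,t]}$ is replaced by a geodesic gives $t-s\leq q\,d(\beta(s),\beta(t))+1$. Thus $\beta$ is a $(q,1)$--quasi-geodesic. By hypothesis it lies in $\{h<D\}$, so its cost is at least $q\,d(a',b')$.

  A competing path follows a geodesic from $a'$ to $a$, then $\gamma$, then a geodesic from $b$ to $b'$. Each of the two geodesics spends time at most $D+1$ in $\{h<D\}$. Therefore:
  \[q\,d(a',b')\leq 1+\len(\gamma)+h(a)+h(b)+2+2(q-1)(D+1)\]
  Dividing by $q$ yields \eqref{detour}.

  Second, if $\alpha$ is a $K$--almost geodesic from $x$ to $w$ along which $h\geq D$, and $h(w)\leq E$, then:
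  \begin{equation}
    \label{entry}
    d(x',w')\leq 12E\tag{$**$}
  \end{equation}
  To prove this, set $P:=d(x',w')$ and $r:=\max\{0,h(x)-E\}$. Let $a$ be the point at distance $r$ from $x$ on a geodesic from $x$ to $x'$. Then $x'\in\pi_\Z(a)$ and $h(a)\leq d(a,x')\leq E+1$, so:
  \[\ell:=d(a,w)+K\leq (E+1)+P+(E+1)+K\leq P+5E\]
  Let $b$ be the point of $\alpha$ with parameter $\min\{r,\len(\alpha)\}$. Since $\len(\alpha)\leq d(x,w)+K\leq r+\ell$, the part of $\alpha$ from $b$ to $w$ has length at most $\ell$. In particular, $d(a,b)\leq 2\ell-K$.

  Both $a$ and $b$ lie in $B(x,r)$. If $r>0$, they are joined by a path of length at most $K(2\ell-K)+K\leq 2K\ell$ in $B(x,r+K)=B(x,h(x)-D)$, and $h\geq D$ on this ball. If $r=0$, then $a=b=x$ and we use the constant path. Continuing along $\alpha$, we obtain a path from $a$ to $w$ of length at most $3K\ell$ along which $h\geq D$. By \eqref{detour}:
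  \[P\leq\frac{3K\ell+2E+1}{6K}+2D+3\leq \frac{P+5E}{2}+\frac{E}{2}+3E=\frac{P}{2}+6E\]
  This proves \eqref{entry}.

  Now suppose $d(x,y)\leq h(x)$. It is enough to show that $d(x',y')\leq 24E$ for all choices of $x'$ and $y'$, since the same bound then applies to the pairs $(x,x)$ and $(y,y)$. Apply the sweeping condition to $x$ and a geodesic $\sigma$ from $y$ to $y'$, obtaining $\alpha_0,\dots,\alpha_N$. Let $m_i$ be the minimum of $h$ on $\alpha_i$. Then $|m_i-m_{i+1}|\leq K$ and $m_N=0<D$.

  \par{\bf Case 1, $h(x)<D$: }
  Here $d(x,y)<D$ and $h(y)<2D$, so $d(x',y')\leq 4D+2\leq 4E$.

  \par{\bf Case 2, $h(x)\geq D$ and $m_0<D$: }
  Let $w$ be the first point of $\alpha_0$ with $h(w)=D$. Applying \eqref{entry} to the part of $\alpha_0$ from $x$ to $w$ gives $d(x',w')\leq 12E$. Since $\len(\alpha_0)\leq h(x)+K$ and $d(x,w)\geq h(x)-D$, we have $d(w,y)\leq E$, and hence $h(y)\leq D+E$. Thus $d(w',y')\leq (D+1)+E+(D+E+1)\leq 4E$, and $d(x',y')\leq 16E$.

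  \par{\bf Case 3, $m_0\geq D$: }
  Let $i$ be the least index with $m_{i+1}<D$, so that $D\leq m_i\leq E$. Let $w$ be a point of $\alpha_i$ with $h(w)=m_i$, and let $u$ be the terminal point of $\alpha_i$. Since $u$ lies on $\sigma$, we have $y'\in\pi_\Z(u)$. Apply \eqref{entry} to the part of $\alpha_i$ from $x$ to $w$, and to the reverse of the part from $w$ to $u$:
  \[d(x',y')\leq d(x',w')+d(w',y')\leq 24E\qedhere\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ArzCasGruHum17}
G.~N. Arzhantseva, C.~H. Cashen, D.~Gruber, and D.~Hume, \emph{Characterizations of Morse quasi-geodesics via superlinear divergence and sublinear contraction}, Doc. Math. \textbf{22} (2017), 1193--1224.

\bibitem{BesBroFuj15}
M.~Bestvina, K.~Bromberg, and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{122} (2015), 1--64.

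\bibitem{BriHae99}
M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BriHow93}
B.~Brink and R.~B. Howlett, \emph{A finiteness property and an automatic structure for Coxeter groups}, Math. Ann. \textbf{296} (1993), 179--190.

\bibitem{CalWie21}
M.~Calvez and B.~Wiest, \emph{Morse elements in Garside groups are strongly contracting}, arXiv:2106.14826.

\bibitem{Cas20}
C.~H. Cashen, \emph{Morse subsets of CAT(0) spaces are strongly contracting}, Geom. Dedicata \textbf{204} (2020), 311--314.

\bibitem{DruMozSap10}
C.~Dru\c{t}u, S.~Mozes, and M.~Sapir, \emph{Divergence in lattices in semisimple Lie groups and graphs of groups}, Trans. Amer. Math. Soc. \textbf{362} (2010), 2451--2505.

\bibitem{DruSprZbi25}
C.~Dru\c{t}u, D.~Spriano, and S.~Zbinden, \emph{Weak Morse properties in spaces with bounded combings}, arXiv:2503.21325.

\bibitem{Eps92}
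D.~B.~A. Epstein, J.~W. Cannon, D.~F. Holt, S.~V.~F. Levy, M.~S. Paterson, and W.~P. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{Gen19}
A.~Genevois, \emph{Hyperbolicities in CAT(0) cube complexes}, Enseign. Math. \textbf{65} (2019), 33--100.

\bibitem{HolRee12}
D.~F. Holt and S.~Rees, \emph{Artin groups of large type are shortlex automatic with regular geodesics}, Proc. Lond. Math. Soc. \textbf{104} (2012), 486--512.

\bibitem{HolRee13}
D.~F. Holt and S.~Rees, \emph{Shortlex automaticity and geodesic regularity in Artin groups}, Groups Complex. Cryptol. \textbf{5} (2013), 1--23.

\bibitem{IslWei24}
M.~Islam and T.~Weisman, \emph{Morse properties in convex projective geometry}, arXiv:2405.03269.

\bibitem{KenRic21}
C.~Kent and R.~Ricks, \emph{Asymptotic cones and boundaries of CAT(0) spaces}, Indiana Univ. Math. J. \textbf{70} (2021), 1441--1469.

\bibitem{Lan13}
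U.~Lang, \emph{Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. \textbf{5} (2013), 297--331.

\bibitem{LenRaf11}
A.~Lenzhen and K.~Rafi, \emph{Length of a curve is quasi-convex along a Teichm\"uller geodesic}, J. Differential Geom. \textbf{88} (2011), 267--295.

\bibitem{Min96}
Y.~N. Minsky, \emph{Quasi-projections in Teichm\"uller space}, J. Reine Angew. Math. \textbf{473} (1996), 121--136.

\bibitem{Osi16}
D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016), 851--888.

\bibitem{RafVer21}
K.~Rafi and Y.~Verberne, \emph{Geodesics in the mapping class group}, Algebr. Geom. Topol. \textbf{21} (2021), 2995--3017.

\bibitem{RusSprTra22}
J.~Russell, D.~Spriano, and H.~C. Tran, \emph{The local-to-global property for Morse quasi-geodesics}, Math. Z. \textbf{300} (2022), 1557--1602.

\bibitem{Sis16}
A.~Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. \textbf{283} (2016), 649--658.

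\bibitem{SisZal22}
A.~Sisto and A.~Zalloum, \emph{Morse subsets of injective spaces are strongly contracting}, arXiv:2208.13859.

\bibitem{Sul14}
H.~Sultan, \emph{Hyperbolic quasi-geodesics in CAT(0) spaces}, Geom. Dedicata \textbf{169} (2014), 209--224.

\end{thebibliography}

\end{document}
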